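\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,enumitem,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\let\defn\textbf
\newcommand{\hG}{\widehat G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Classifying pinned equivalence relations via CLI groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Borel orbit equivalence relation of an arbitrary Polish group is pinned if and only if it is Borel reducible to an action of a Polish group with a complete left-invariant metric (a CLI group). This is the converse of a theorem of Hjorth, and shows that an unpinned virtual class is the only obstruction to classifying such a relation by CLI group actions.

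The main step is a representation theorem: whenever the groupoid of a Polish group action is left-complete, its orbit equivalence relation is Borel reducible to an action of a CLI group. That group is a completion of a free group generated by morphisms of the groupoid. The other ingredients are Chen's representation of Polish groupoids by group actions and an elementary chain argument in the Gandy--Harrington topology.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic aim of invariant descriptive set theory is to read off, from an equivalence relation alone, which kinds of Polish groups can classify it. This paper does so for the \defn{CLI groups}, the Polish groups with a compatible complete left-invariant metric. These include the locally compact groups, the solvable groups, and the groups with a two-sided invariant metric, and they form the setting of Becker's dichotomy theorems \cite{Bec}. An equivalence relation is \defn{CLI-classifiable} if it is Borel reducible to the orbit equivalence relation of a Borel action of a CLI group.

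The standard obstruction to CLI-classifiability comes from forcing. Let $E$ be an analytic equivalence relation on a Polish space. A \defn{virtual $E$-class} is a poset $\mathbb P$ together with a $\mathbb P$-name $\tau$ for a point, such that $\mathbb P\times\mathbb P$ forces the two evaluations of $\tau$ to be $E$-equivalent. Following Kanovei \cite[Ch.~17]{Kan}, we call $E$ \defn{pinned} if every such $\tau$ is forced to be equivalent to a fixed point of the ground model. Pinnedness passes downward along Borel reductions. Equality of countable sets of reals is not pinned, as one sees by generically enumerating an uncountable set. See \cite[Ch.~2]{LZ} and the survey \cite{Sha}.

Hjorth \cite{Hjo} (see \cite[17.4]{Kan}) proved that orbit equivalence relations of CLI groups are pinned. Thompson \cite{Tho} proved a converse for \emph{groups}: if all actions of $G$ are pinned, then $G$ is CLI. This leaves the converse for \emph{equivalence relations}. By a \defn{Borel orbit equivalence relation} we mean one which is induced by a Borel action of a Polish group and is a Borel set of pairs.

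\begin{question}\label{qu}
Is every pinned Borel orbit equivalence relation CLI-classifiable?
\end{question}

The given group may be far from CLI, so a new group has to be found. No fixed group will do: Allison--Panagiotopoulos \cite{AP} showed that the CLI-classifiable relations form a proper hierarchy of length $\omega_1$. We answer Question~\ref{qu} positively.

\begin{theorem}\label{main}
Let $E$ be a Borel orbit equivalence relation, or more generally an equivalence relation Borel reducible to one. Then $E$ is pinned if and only if it is CLI-classifiable.
\end{theorem}

By Chen's representation theorems \cite{Ch1,Ch2}, this applies to the orbit equivalence relation of any open (quasi-)Polish groupoid, provided that relation is Borel. We make no claim about pinned relations which are not Borel.

One consequence is that CLI-classifiability is closed under extensions, with no uniformity assumption on the groups or the reductions used in the fibers.

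\begin{corollary}\label{ext}
Let $E$ be a Borel orbit equivalence relation and $f$ a Borel homomorphism from $E$ to a CLI-classifiable equivalence relation $F$. If the restriction of $E$ to the preimage of each $F$-class is CLI-classifiable, then so is $E$.
\end{corollary}

\subsection{Left-complete groupoids}

The proof of Theorem~\ref{main} passes through the groupoid analog of the CLI property. Our groups act on the right. A sequence $(g_n)$ in a topological group is \defn{left-Cauchy} if $g_n^{-1}g_m\to1$ as $m,n\to\infty$. We call a Polish $G$-space $X$ \defn{left-complete} if
\[
(g_n)\text{ is left-Cauchy and }(xg_n)\text{ converges for some }x\in X
\quad\Longrightarrow\quad (g_n)\text{ converges in }G.
\]
This is a property of the action groupoid. For a logic action with the topology of a countable fragment, it says that every elementary embedding between countable models is onto. Such embeddings were introduced for general actions by Becker \cite{Bec}, and Lupini--Panagiotopoulos \cite{LP} used them to obstruct CLI-classifiability. They correspond to the homomorphisms between the canonical structures of \cite{Ch1}. For a single structure, the link with CLI groups is Gao's theorem \cite{Gao1}, extended to metric structures in \cite{BDNT}.

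Writing $E^X_G$ for the orbit equivalence relation, the two halves of the proof are as follows.

\begin{theorem}\label{half1}
Let $X$ be a free Polish $G$-space and $f$ a Borel reduction of a pinned equivalence relation $E$ to $E_G^X$. Then the image of $f$ lies in an invariant Borel set which is a left-complete Polish $G$-space in some topology compatible with its Borel structure.
\end{theorem}

\begin{theorem}\label{half2}
If $X$ is a left-complete Polish $G$-space, then $E^X_G$ is CLI-classifiable.
\end{theorem}

In Theorem~\ref{half2} the action need not be free, and $E_G^X$ need not be Borel. The proof of Theorem~\ref{half1} adapts to Polish group actions the classical construction of an uncountable model from a proper elementary extension; see Gregory \cite{Gre}.

\subsection{From groupoids to groups}

Most of the work goes into Theorem~\ref{half2}. We topologize a free group $\Gamma$ whose generators are morphisms $x\to xg$ of the action groupoid. Completing free groups in Graev-type metrics is a familiar way to build Polish groups (see \cite{DG}), but our topology is defined differently. It has to meet two competing demands. A small word which is a \emph{path}, meaning that its letters are composable, must have a small composite in $G$. On the other hand, all left-Cauchy sequences must converge in the completion, including those whose letters jump between orbits. About the latter, left-completeness says nothing directly.

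We therefore simulate an arbitrary word by a path inside one orbit, lowering the precision of the simulation when two letters fail to compose. If the precision drops far enough at once, the rest of the simulation is determined by finite data. This gives the compactness needed to apply left-completeness. We make no canonical choice of the successive precisions. Instead we allow many choices, called \emph{tracks}, and call $w\in\Gamma$ small if the simulations of $v$ and $vw$ end close together whenever their tracks agree away from the precisions affected by $w$. An amalgamation lemma for tracks (Lemma~\ref{amalg}) shows that this defines a group topology, and also drives the proof that the completion is CLI.

\subsection{Contents of paper}

Section~\ref{sec:prelim} lists the results we quote. Section~\ref{sec:pinned} proves Theorem~\ref{half1}. Sections~\ref{sec:tracks} and~\ref{sec:pairs} introduce tracks and develop their combinatorics. Section~\ref{sec:group} constructs the CLI group. Section~\ref{sec:red} constructs the reduction and completes the proofs.

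\section{Preliminaries}\label{sec:prelim}

Our general references are \cite{Kec,Gao2}. Throughout, $G$ is a Polish group with a compatible left-invariant metric $d_G$, and $|g|:=d_G(1,g)$.

\subsection{Completions}

A sequence is \defn{right-Cauchy} if $g_mg_n^{-1}\to1$. In a Polish group, a sequence which is both left- and right-Cauchy converges. Hence a Polish group is CLI as soon as every left-Cauchy sequence from some dense subgroup is right-Cauchy. The two-sided completion of a separable metrizable group is Polish.

The completion $\hG$ of $(G,d_G)$ is a Polish monoid, with jointly continuous multiplication and isometric left translations. An element $\iota\in\hG$ with a right inverse $\iota'$ belongs to $G$. Indeed, if $G\ni g_n\to\iota$, then $d_G(g_n^{-1},\iota')=d_G(1,g_n\iota')\to0$, so $(g_n)$ is also right-Cauchy.

\subsection{Actions}

We use the following results.
\begin{enumerate}[label=(A\arabic*),leftmargin=3em]
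\item Every Borel $G$-space has a compatible Polish topology making the action continuous. This topology can be chosen to make countably many given Borel equivariant maps into Polish $G$-spaces continuous. (Preimages of open sets under such maps are countable unions of Vaught transforms $A^{\triangle V}$, which can be made open; see \cite[Ch.~5]{BK}, \cite[\S4.4]{Gao2}.)
\item Disjoint invariant analytic sets are separated by an invariant Borel set \cite[\S5.4]{Gao2}.
\item Every Borel orbit equivalence relation is Borel bireducible with that of a \emph{free} Borel action of a Polish group. This is due to Chen \cite[Theorem~1.2 and the paragraph before it]{Ch2}, and rests on \cite{Ch1}.
\end{enumerate}

\subsection{Effective descriptive set theory}

Call a point $x$ \defn{low} if $\omega_1^x=\omega_1^{CK}$. The following facts are standard and relativize to any parameter; see \cite[Ch.~1]{Gao2} and \cite{Kec73}.
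\begin{enumerate}[label=(E\arabic*),leftmargin=3em]
\item The $\Delta^1_1$ sets have a $\Pi^1_1$ set of integer codes, and category quantifiers preserve $\Delta^1_1$ uniformly in the codes.
\item The low points form a $\Sigma^1_1$ set which meets every nonempty $\Sigma^1_1$ set. A low point outside a $\Sigma^1_1$ set $A$ lies in a $\Delta^1_1$ set disjoint from $A$.
\item If $x$ is low, then $(x,h)$ is low for comeagerly many $h$.
\item The Gandy--Harrington topology, generated by the $\Sigma^1_1$ sets, is strong Choquet.
\end{enumerate}

\section{Pinned free actions}\label{sec:pinned}

In this section, we prove Theorem~\ref{half1}. After relativizing, we may assume that $(G,d_G)$, $X$ and the action are recursively presented, and that the saturation $Y$ of the image of $f$ is $\Sigma^1_1$.

\subsection{Embeddings}

For $A\subseteq X$ and $x\in X$, put $A_x:=\{g\in G\mid xg\in A\}$. An element $\iota\in\hG$ is an \defn{embedding} $y\to x$ if
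\[
\iota A_y\subseteq\overline{A_x}\qquad\text{for all $\Sigma^1_1$ sets }A\subseteq X,
\]
with closure taken in $\hG$. It is \defn{proper} if $\iota\notin G$. Embeddings compose, and each $g\in G$ is an embedding $xg\to x$. If $y$ embeds into $x$, then every invariant $\Sigma^1_1$ set containing $y$ contains $x$.

We need a variant of lower complexity. The $1$-Lipschitz maps $\varphi:\hG\to[0,1]$ form a compact metrizable space under pointwise convergence, on which $\hG$ acts continuously by $(\varphi\iota)(g):=\varphi(\iota g)$. For Borel $A\subseteq X$, let $\varphi_A(x)$ be the map sending $\iota$ to the infimum of all $\eps$ such that $A_x$ is nonmeager in the $\eps$-ball around $\iota$, truncated at $1$. Then $\varphi_A$ is Borel and $G$-equivariant. Call $\iota$ a \defn{weak embedding} $y\to x$ if $\varphi_A(y)=\varphi_A(x)\iota$ for all $\Delta^1_1$ sets $A$. By (E1), this is a $\Sigma^1_1$ condition on $(\iota,y,x)$.

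\begin{lemma}\label{weak}
A weak embedding $\iota:y\to x$ into a low point $x$ is an embedding.
\end{lemma}
\begin{proof}
Let $A$ be $\Sigma^1_1$, let $g\in A_y$, and let $\eps\in(0,1)$ be rational. Put
\[
A':=\{z\mid\exists h\,(|h|<\eps\text{ and }zh\in A)\}.
\]
Then $A'$ is $\Sigma^1_1$, and $A'_y$ contains the $\eps$-ball around $g$ in $G$. Suppose that $A'_x$ misses the $\eps$-ball around $\iota g$. By (E2) and (E3), there is a $\Delta^1_1$ set $C$ disjoint from $A'$ with $C_x$ nonmeager in that ball. Then $\varphi_C(y)(g)=\varphi_C(x)(\iota g)<\eps$, so $C_y$ meets $A'_y$, which is absurd. Hence $d_G(\iota g,A_x)<2\eps$.
\end{proof}

\subsection{Chains}

A \defn{chain} is an ordinal-indexed sequence of points $x_\alpha$ with embeddings $\iota_{\alpha\beta}:x_\alpha\to x_\beta$ for $\alpha\le\beta$, such that $\iota_{\alpha\alpha}=1$ and $\iota_{\alpha\gamma}=\iota_{\beta\gamma}\iota_{\alpha\beta}$. A \defn{limit} of the chain is a point $y$ with embeddings $j_\alpha:x_\alpha\to y$ such that $j_\alpha=j_\beta\iota_{\alpha\beta}$ and, for some indices $\alpha_n$ and some $k_n\in G$,
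\begin{equation}\label{limit}
x_{\alpha_n}k_n\to y,\qquad j_{\alpha_n}k_n\to1.
\end{equation}
If $(y,j_\alpha)$ is a limit, then so is its \defn{translate} $(yg,g^{-1}j_\alpha)$ for each $g\in G$.

\begin{lemma}\label{chain}
A chain of countable limit length has a limit, unique up to translation.
\end{lemma}
\begin{proof}
For existence, pass to a cofinal subchain of length $\omega$. We choose $k_n\in G$, and play the points $y_n:=x_nk_n$ with $\Sigma^1_1$ neighborhoods $U_n$ of diameter $\le2^{-n}$ against a winning strategy given by (E4). This produces $y\in\bigcap_nU_n$, so $y_n\to y$.

Put $\theta_{mn}:=k_n^{-1}\iota_{mn}$, an embedding $x_m\to y_n$. Let $V_n\ni y_n$ be a $\Sigma^1_1$ set inside the $n$th response of the strategy. As $\iota_{n,n+1}$ is an embedding, we can choose $k_{n+1}$ arbitrarily close to $\iota_{n,n+1}k_n$ with $y_{n+1}\in V_n$. So the first factor in
\[
\theta_{m,n+1}=(k_{n+1}^{-1}\iota_{n,n+1}k_n)\,\theta_{mn}
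\]
can be made as close to $1$ as we wish. We can thus ensure that each $j_m:=\lim_n\theta_{mn}$ exists, and also keep, for every $n$, finitely many promises made at stage $n$ of the form $d_G(j_mg,\theta_{mn}g)\le2^{-n}$. The promises with $m=n$ and $g=k_n$ give \eqref{limit}.

It remains to make $j_m$ an embedding. Consider the countably many triples $(m,A,O)$, where $A$ is $\Sigma^1_1$ and $O$ is a basic open subset of $G$ meeting $A_{x_m}$. Treat each triple at infinitely many stages $n\ge m$, as follows. Pick $g\in O\cap A_{x_m}$ and make the promise for $m,g$. Since $\theta_{mn}$ is an embedding, $A_{y_n}$ meets a basic open set $O'$ within distance $2^{-n}$ of $\theta_{mn}g$. Take $U_n$ inside the $\Sigma^1_1$ set $\{z\mid A_z\cap O'\neq\emptyset\}$. In the end $d_G(j_mO,A_y)=0$ for every triple, as required.

For uniqueness, let $(y,j_\alpha)$ and $(y',j'_\alpha)$ be limits. For $k,k'\in G$ and $\alpha,\beta\le\gamma$, we have
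\[
d_G(j_\alpha k,j_\beta k')=d_G(\iota_{\alpha\gamma}k,\iota_{\beta\gamma}k')=d_G(j'_\alpha k,j'_\beta k').
\]
By \eqref{limit}, the map $j'_\alpha k\mapsto j_\alpha k$ has dense domain and range. It extends to a surjective isometry of $\hG$ commuting with right multiplication by $G$, which must be left multiplication by some $g\in\hG$. By surjectivity $g$ has a right inverse, so $g\in G$. Let $\alpha_n,k_n$ witness \eqref{limit} for $y'$, so that $j_{\alpha_n}k_n\to g$. For a basic open $A\ni y'$, we eventually have $x_{\alpha_n}k_n\in A$, hence $j_{\alpha_n}k_n\in\overline{A_y}$. So $g\in\overline{A_y}$ and $yg\in\overline A$. Thus $yg=y'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{half1}]
Let $W$ be the invariant $\Sigma^1_1$ set of points having a proper weak embedding into some point. Suppose first that $W\cap Y=\emptyset$. By (A2), take an invariant Borel $X'\supseteq Y$ disjoint from $W$. By (A1), make $X'$ a Polish $G$-space on which $\varphi_A$ is continuous for every $\Delta^1_1$ set $A$. If $g_n\to\iota\in\hG$ and $xg_n\to y$ in $X'$, then $\iota$ is a weak embedding $y\to x$, so $\iota\in G$. Thus $X'$ is left-complete.

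Now suppose that $W\cap Y\neq\emptyset$; we derive a contradiction. Let $B$ be the saturation of the set of $y\in Y$ with a proper weak embedding into a low point. By (E2), $B$ is a nonempty $\Sigma^1_1$ set. By Lemma~\ref{weak}, every point of $B$ has a proper embedding into some point, which again lies in $B$. Using Lemma~\ref{chain} at limit stages, we get a chain $(x_\alpha)_{\alpha<\omega_1}$ in $B$ with every $\iota_{\alpha,\alpha+1}$ proper.

Collapse $\omega_1$. By absoluteness, the chain is still a chain, the action is still free, and $f$ is still a reduction. The chain now has a limit, whose point lies in $Y$. After translating, this point is $f(e)$ for some $e$. By uniqueness of limits, a name for $e$ is a virtual $E$-class. Since $E$ is pinned, there is a ground model point $z\in X$ such that the chain is forced to have a limit of the form $(z,j_\alpha)$. By uniqueness and freeness, two mutually generic extensions contain the same such sequence $(j_\alpha)$, which therefore belongs to the ground model.

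There, the sets $j_\alpha\hG$ form an increasing $\omega_1$-sequence of closed subsets of a Polish space. So $j_{\alpha+1}\in j_\alpha\hG=j_{\alpha+1}\iota_{\alpha,\alpha+1}\hG$ for some $\alpha$. Then $\iota_{\alpha,\alpha+1}$ has a right inverse, contradicting its properness.
\end{proof}

\section{Words and tracks}\label{sec:tracks}

From here on, $X$ is a left-complete Polish $G$-space with a complete compatible metric $d$, and $\Lambda\le G$ is a countable dense subgroup with a fixed enumeration. In this section, we explain how to simulate a word in the morphisms of the action groupoid inside a single orbit.

\subsection{Partitions and moves}

Fix increasingly fine finite partitions $\cD_i$ ($i\ge0$) of $\Lambda$, each invariant under inversion, such that every singleton is eventually a class and $\{g\in\Lambda\mid |g|<2^{-j}\}$ is a union of $\cD_i$-classes for $j\le i$.

We also choose increasingly fine finite Borel partitions $\cA_i$ ($i\ge0$) of $X$, with equivalence relations $\sim_i$, and increasingly fine countable Borel partitions $\cP_q$ ($q\ge1$) of $X$. A member of $\cP_q$ is a \defn{cell of level $q$}; the level is regarded as part of the cell.

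An \defn{$i$-move} is a pair $(V,A)\in\cD_i\times\cA_i$. Applied at $x\in X$, it outputs the first $h\in V$ with $xh\in A$, or $h=1$ if there is none, and moves $x$ to $xh$. A \defn{$q$-program} is a sequence of at most $2^q$ moves of indices at most $2^q$. They are applied in turn, and the output of the program is the product of their outputs. There are finitely many $q$-programs. We require:
\begin{enumerate}[label=(P\arabic*),leftmargin=3em]
\item If $x\sim_{i+1}x'$ and $g\in\Lambda$, then $xh\sim_ix'g$ for some $h$ in the $\cD_i$-class of $g$.
\item $\cP_q$ refines $\cA_{2^q}$, and its cells have diameter at most $2^{-q}$.
\item On each cell of level $q+1$, each $q$-program has constant output and moves all points into a single cell of level $q$.
\item Each cell is a union of $\sim_i$-classes for some $i$.
\end{enumerate}
These are arranged by recursion. For (P1), make each $AV^{-1}$ with $(V,A)\in\cD_i\times\cA_i$ a union of $\sim_{i+1}$-classes. Choose $\cP_q$ after $\cA_{2^q}$ and $\cP_{q-1}$ to satisfy (P2) and (P3). For (P4), treat one previously defined cell at each stage, by bookkeeping.

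For a cell $t$ of level $p$, let $\sigma(t)$ be the largest $q$ with $2\le q<p$ such that the cell of level $q+1$ containing $t$ is a union of $\sim_{2^{p-1}}$-classes. Put $\sigma(t):=1$ if there is no such $q$. Call $B\subseteq X$ \defn{bounded} if it meets only finitely many cells of each level. By (P4),
\begin{equation}\label{bdd}
\min\{\sigma(t)\mid t\in\cP_p,\ t\cap B\ne\emptyset\}\to\infty\quad\text{as }p\to\infty,\qquad\text{for bounded }B.
\end{equation}

\subsection{Words}

Let $\Gamma$ be the free group on the pairs $(x,g)\in X\times(\Lambda\setminus\{1\})$; by convention $(x,1):=1$. We view $(x,g)$ as an edge from $x$ to $xg$ with \defn{label} $g$, and its inverse as the reversed edge with label $g^{-1}$. Both are called \defn{letters}. A \defn{path} is a product of consecutive edges. We write $\ell$ for reduced word length and $\lambda$ for the homomorphism multiplying the labels.

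The letter $(x,g)^{\pm1}$ is \defn{invisible} at level $q$ if $|g|<2^{-q}$ and $x,xg$ lie in the same cell of level $q$. Form a graph on $\cP_q$ with an edge $(s,g,t)$ from $s$ to $t$, labeled $g$, whenever there is a letter $(x,g)$ visible at level $q$ with $x\in s$ and $xg\in t$. Let $\Gamma_q$ be the free group on these edges. Let $\rho_q:\Gamma\to\Gamma_q$ send visible letters to their edges and invisible ones to $1$. For $q\le p$, this factors through a homomorphism $\Gamma_p\to\Gamma_q$, also written $\rho_q$. These maps send paths to paths.

The following notions depend on a \defn{base point} $x\in X$, which we suppress. Words being compared always have the same base point. Let $L_q\subseteq\Gamma_q$ consist of the paths starting at the cell of $x$. It is a subtree of the Cayley tree of $\Gamma_q$, and $\rho_q(L_p)\subseteq L_q$. For $v\in\Gamma$, factor the reduced word $\rho_q(v)$ as
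\[
\rho_q(v)=e_q(v)\,f_q(v),
\]
where $e_q(v)$ is its longest prefix in $L_q$. Thus $e_q(v)$ is the point of $L_q$ nearest to $\rho_q(v)$. Let $t_q(v)$ be the cell at which this path ends, and put $\sigma_v(q):=\sigma(t_q(v))$.

For $q\le p$, the geodesic from $\rho_q(e_p(v))\in L_q$ to $\rho_q(v)$ leaves $L_q$ at $e_q(v)$. So there is a path $e_{pq}(v)$, from the cell containing $t_p(v)$ to $t_q(v)$, such that
\begin{equation}\label{epoch}
e_q(v)=\rho_q(e_p(v))\,e_{pq}(v),\qquad \rho_q(f_p(v))=e_{pq}(v)\,f_q(v),
\end{equation}
with no cancellation in the second product.

A level $p$ is \defn{changed} for $(v,v')$ if $e_p(v)\ne e_p(v')$. Equivalently, the geodesic from $\rho_p(v)$ to $\rho_p(v')$ has an edge in $L_p$.

\begin{lemma}\label{change}
Let $v'=vw$.
\begin{enumerate}[label=(\alph*)]
\item If $p$ is unchanged, then $t_p(v')=t_p(v)$ and $f_p(v')=f_p(v)\rho_p(w)$.
\item If $p$ is changed, then $e_p(v)^{-1}e_p(v')$ is a subword of $\rho_p(w)$. Moreover, for $q\le p$ and $u\in\{v,v'\}$, the word $f_q(u)$ consists of at most $\ell(w)$ images of letters of $w^{\pm1}$, and $t_q(u)$ contains an endpoint of a letter of $w$.
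\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. In (b), the geodesic from $\rho_p(v)$ to $\rho_p(v')$ passes through both nearest points. So $\rho_p(w)=f_p(v)^{-1}\,e\,f_p(v')$ without cancellation, where $e=e_p(v)^{-1}e_p(v')$ is a nonempty path from $t_p(v)$ to $t_p(v')$. This gives the case $q=p$, and \eqref{epoch} gives the rest.
\end{proof}

\subsection{Tracks}

A \defn{track} for $v$ is a finite set $S$ of levels containing $1$, such that $q\ge\sigma_v(p)$ whenever $p>q$ are consecutive in $S$. We read $S$ downward from its \defn{top} $N:=\max S$, and call $p\to q$ a \defn{step}. The step is \defn{regular} if $q=\sigma_v(p)$. An \defn{$r$-track} is a track with at most $r$ consecutive irregular steps.

A track prescribes a sequence of moves, applied starting at the base point $x$. At level $N$ we read the reduced path $e_N(v)$. After each step $p\to q$, we read $e_{pq}(v)$ at level $q$. For $l\le2^{q-1}$, the $l$th edge read at level $q$ is simulated by the $(2^q-l)$-move $(V,A)$, where $V$ contains its label and $A$ contains its terminal cell. Any further edges at that level are ignored.

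For $p\in S$, let $\val_p(S)\in\Lambda$ be the product of the outputs at levels $\ge p$. The \defn{value} of the track is $\val(S):=\val_1(S)$, and its \defn{endpoint} is $x\val(S)$. These also depend on $v$, which will be clear from context. To control the number of edges read, put
\[
c(v):=\sup\Bigl(\bigl\{\ell(\rho_q(v))/q\bigm| q\ge1\bigr\}\cup\bigl\{\ell(\rho_q(f_p(v)))/q\bigm|\sigma_v(p)\le q\le p\bigr\}\Bigr).
\]
By \eqref{epoch}, a track reads at most $c(v)q$ edges at level $q$. Call $p$ \defn{$r$-large} if $rq\le2^{q-1}$ for all $q\ge p$.

\begin{lemma}\label{track}
Let $S$ be a track for $v$, let $c(v)\le r$, and let $p\in S$ be $r$-large.
\begin{enumerate}[label=(\alph*)]
\item Every edge read at a level $q\ge p$ is simulated, with output in the $\cD_{2^{q-1}}$-class of its label.
\item Suppose $p\to P$ is a regular step with $P\ge2$. Then $\val_p(S)^{-1}\val(S)$ and the cell of level $P$ containing the endpoint depend only on $x$, $\rho_p(v)$ and $S\cap[1,p]$. They range over a finite set depending only on $p$.
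\end{enumerate}
\end{lemma}
\begin{proof}
No edge is ignored at levels $q\ge p$. We show by induction that after $l$ edges at such a level $q$, the current point is $\sim_{2^q-l}$-equivalent to the points of the current cell. This holds initially. It passes from a level $q'$ to the next level $q$, since $2^q\le2^{q'-1}$. An edge from $s$ to $t$ with label $g$ comes from some $x'\in s$ with $x'g\in t$. So by (P1), the move simulating it finds an output of the requested kind. This continues the induction and proves (a).

In particular, $x\val_p(S)$ is $\sim_{2^{p-1}}$-equivalent to the points of $t_p(v)$. In (b), the cell of level $P+1$ containing $t_p(v)$ is one of the finitely many unions of $\sim_{2^{p-1}}$-classes, and so it contains $x\val_p(S)$. The remaining moves form a $P$-program determined by the stated data. Now apply (P3).
\end{proof}

We will often take limits of tracks. Let $S_n$ be $r$-tracks for words $v_n$, with varying base points. After passing to a subsequence, for every $p$, both $\sigma_{v_n}(p)$ and the truth value of $p\in S_n$ are eventually constant. We always do this, and write $S_\infty$ for the set of levels eventually in $S_n$.

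\begin{lemma}\label{limtrack}
If $S_\infty$ is infinite, then there are $p>P$ with $P$ arbitrarily large such that $p\to P$ is a regular step of $S_n$ for all large $n$. The set $S_\infty$ is infinite whenever there are $p_n\in S_n$ tending to infinity and a bounded set meeting $t_q(v_n)$ for all $n$ and all $q\le p_n$.
\end{lemma}
\begin{proof}
Consecutive elements of $S_\infty$ eventually form a step of $S_n$, and one of any $r+1$ consecutive steps is regular. This proves the first claim. If $S_\infty$ were finite in the second, then $S_n$ would have steps to $\max S_\infty$ from levels $\le p_n$ tending to infinity, contrary to \eqref{bdd}.
\end{proof}

\section{Pairs of tracks}\label{sec:pairs}

In this section, we say when tracks for two words agree closely enough to be compared, and show that this notion admits amalgamation.

Let $C^0(v,v')$ be the set of changed levels, and thicken it downward by
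\[
C^{k+1}(v,v'):=\bigcup_{p\in C^k(v,v')}\bigl[\min(\sigma_v(p),\sigma_{v'}(p)),\,p\bigr].
\]
These sets increase with $k$, and each of their elements is at most some changed level.

\begin{lemma}\label{triangle}
$C^k(v,v'')\subseteq C^k(v,v')\cup C^k(v',v'')$.
\end{lemma}
\begin{proof}
This is clear for $k=0$. For the inductive step, let $p\in C^k(v,v'')$. By symmetry it suffices to cover $[\sigma_{v''}(p),p]$. If $p\in C^k(v',v'')$, this interval lies in $C^{k+1}(v',v'')$. Otherwise $p\in C^k(v,v')$ and $\sigma_{v''}(p)=\sigma_{v'}(p)$, so it lies in $C^{k+1}(v,v')$.
\end{proof}

An \defn{$r$-pair} for $(v,v')$ consists of $r$-tracks $S$ for $v$ and $S'$ for $v'$ such that
\begin{itemize}
\item $c(v),c(v')\le r$, and $S,S'$ have the same top;
\item $S,S'$ have the same steps $p\to q$ with $p\notin C^r(v,v')$.
\end{itemize}
An $r$-pair is also an $s$-pair for $s\ge r$.

\subsection{Amalgamation}

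\begin{lemma}\label{amalg}
Let $(S,S'')$ be an $r$-pair for $(v,v'')$, and let $c(v')\le2r+3$. Then there is a track $S'$ for $v'$ such that $(S,S')$ and $(S',S'')$ are $(2r+3)$-pairs.
\end{lemma}
\begin{proof}
Let $a(p)$ be the least $k$ with $p\in C^k(v,v')$, or $\infty$ if there is none. Define $b(p)$ in the same way from $(v',v'')$. We use two facts, the second of which follows from Lemma~\ref{triangle}.
\begin{enumerate}[label=(\arabic*)]
\item If $p\to q$ is an allowed step for $v$ or for $v'$, then $a\le a(p)+1$ on $[q,p]$. The same holds for $b$, with $v',v''$.
\item If $a(p),b(p)>r$, then $S$ and $S''$ have the same step from $p$, if any.
\end{enumerate}
Note also that a step from $p$ with $a(p)>0$ is allowed, or regular, for $v$ exactly when it is so for $v'$. Likewise for $b$ and $v''$.

\emph{Prescribed steps.} Put $k:=2r+2$. We prescribe the steps of $S$ from levels with $a>k$, and the steps of $S''$ from levels with $b>k$. Distinct prescribed steps $p\to q$ have disjoint intervals $(q,p]$. Indeed, suppose $p\to q$ is in $S$ with $a(p)>k$, and $p''\in S''\cap(q,p]$ has $b(p'')>k$. Then $b(p)\ge k$ by (1), so $p\to q$ is in $S''$ by (2), and $p''=p$. The other case is symmetric.

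A \defn{gap} is a maximal interval $(q,p]\subseteq(1,\max S]$ disjoint from the prescribed intervals. We obtain $S'$ from the prescribed steps by filling each gap with steps leading from $p$ to $q$. Every level in a gap lies in the interval of an unprescribed step of $S$, and in that of an unprescribed step of $S''$. So $a,b\le k+1$ on the gaps, by (1). Hence, however we fill them, (2) shows that $S'$ and $S$ have the same steps from levels with $a>k+1=2r+3$. The same holds for $S''$ and $b$. It remains to fill the gaps so that $S'$ is a $(2r+3)$-track.

\emph{Filling the gaps.} Call the gap $(q,p]$ \defn{long} if $\sigma_{v'}(p)\ge q$. In that case, iterate $s\mapsto\max(\sigma_{v'}(s),q)$ from $p$. The first step is regular, and only the last can be irregular.

Otherwise the gap is \defn{short}. Then $q>1$, so there is a prescribed step from $q$. Say it is a step of $S$ with $a(q)>k$; the other case is symmetric. By (1), $a(p)\ge k$. Also $p\in S$: either $p$ is the top, or the prescribed step into $p$ starts at a level with $a\ge k-1>r$, and so belongs to $S$ by (2). Let $s_1>\dots>s_l=q$ be the longest final segment of $S\cap[q,p)$, read downward, on which $a>0$. We \defn{fill the gap from $S$} by
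\[
p\to s_1\to\dots\to s_l.
\]
These steps are allowed for $v'$, and all but perhaps the first are steps of $S$. So at most $r+1$ consecutive ones are irregular. Moreover:
\begin{enumerate}[label=(\arabic*),start=3]
\item A step in this gap with $a\ge2$ at its lower end is a step of $S$.
\end{enumerate}
For the first step, this holds because the predecessor of $s_1$ in $S$ then has $a\ge1$, and so equals $p$ by maximality of the segment.

\emph{Irregular runs.} Suppose $S'$ has $2r+4$ consecutive irregular steps. None of the last $2r+3$ lies in a long gap, since an irregular step there follows a regular one. One of the last $r+2$ is therefore prescribed. Say it is a step of $S$ from a level with $a\ge2r+3$. By (1), the $r+1$ steps before it have $a\ge r+2$ at both ends.

We claim that each of these $r+1$ steps belongs to $S$. For a prescribed step, use (2). For a step in a gap filled from $S$, use (3). Finally, consider a step in a gap filled from $S''$. It starts at most $r+1$ steps above the bottom of that gap, where $b\ge2r+3$. So $b\ge r+2$ at both of its ends. It belongs to $S''$ by the symmetric form of (3), and hence to $S$ by (2). Thus $S$ has $r+1$ consecutive irregular steps, a contradiction.
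\end{proof}

\subsection{Comparing values}

\begin{lemma}\label{compare}
Let $(S,S')$ be an $r$-pair for $(v,vw)$, and suppose some level is changed. Let $p^*$ be the highest level of $S$ which is at most some changed level. Then $S$ and $S'$ coincide down to and including $p^*$.

Let $p\in S$ and $p'\in S'$ lie in $[q,p^*]$, where $q$ is $r$-large. Then there are letters $b_1,\dots,b_k$ of $w^{\pm1}$, with $k\le3\ell(w)$, such that
\[
\val_p(S)^{-1}\val_{p'}(S')=h_1\cdots h_k,\qquad
\rho_q(b_1\cdots b_k)=\rho_q(e_p(v))^{-1}\rho_q(e_{p'}(vw)).
\]
Here, for each $l$, there is a level $q_l\ge q$ at which $b_l$ is visible, and $h_l$ lies in the $\cD_{2^{q_l-1}}$-class of the label of $b_l$.
\end{lemma}
\begin{proof}
The levels of $S$ above $p^*$ lie outside $C^r(v,vw)$, which gives the first claim. Both tracks read the same edges at those levels. At level $p^*$ they read geodesics from a common vertex to $e_{p^*}(v)$ and $e_{p^*}(vw)$. The moves agree along the common initial segment of these geodesics. The two remaining parts together form the geodesic between $e_{p^*}(v)$ and $e_{p^*}(vw)$.

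By \eqref{epoch}, the edges read at lower levels are images of distinct letters of $f_{p^*}(v)$ and $f_{p^*}(vw)$, respectively. So by Lemma~\ref{change}, at most $3\ell(w)$ edges are read in total after the tracks separate, and all are images of letters of $w^{\pm1}$. List those read by $S$ at levels $\ge p$, inverted and in reverse order, followed by those read by $S'$ at levels $\ge p'$. The two equations now follow from Lemma~\ref{track}(a) and \eqref{epoch}.
\end{proof}

\section{The CLI group}\label{sec:group}

In this section, we topologize $\Gamma$ and show that its completion is a CLI Polish group.

\subsection{The topology}

For tracks with a common base point $x$, define the pseudometric
\[
\dist(S,S'):=|\val(S)^{-1}\val(S')|+d(x\val(S),x\val(S')).
\]
For $w\in\Gamma$, let $\mu_r(w)$ be the supremum of $\dist(S,S')$ over all base points, all $v\in\Gamma$, and all $r$-pairs $(S,S')$ for $(v,vw)$, with $\sup\emptyset=0$. Let $\kappa_r(w)$ be the supremum of the numbers
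\begin{equation}\label{kappa}
\frac{\ell(\rho_q(w))}{q}\quad(q\ge1)\qquad\text{and}\qquad\frac{\ell(\rho_q(f_p(u)))+1}{q},
\end{equation}
the latter over all base points, $v\in\Gamma$, $u\in\{v,vw\}$, $p\in C^r(v,vw)$, and $\sigma_u(p)\le q\le p$. Both $\mu_r$ and $\kappa_r$ increase with $r$, vanish at $1$, and are invariant under inversion.

\begin{lemma}\label{norms}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $\kappa_r(w)\le\ell(w)+1$ and $\kappa_r(ww')\le\kappa_r(w)+\kappa_r(w')$.
\item $c(vw)\le c(v)+\kappa_0(w)$.
\item If $q\kappa_r(w)<1$, then $\rho_q(w)=1$ and $q\notin C^{r+1}(v,vw)$.
\item If $\kappa_0(w)\le1$, then $\mu_r(ww')\le\mu_{2r+3}(w)+\mu_{2r+3}(w')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first bound in (a) follows from Lemma~\ref{change}(b). For the second, put $v'=vw$ and $v''=v'w'$, and let $p\in C^r(v,v'')$. By symmetry, consider only $u=v''$. If $p\in C^r(v',v'')$, the second ratio in \eqref{kappa} is at most $\kappa_r(w')$. Otherwise $p\in C^r(v,v')$ by Lemma~\ref{triangle}, and Lemma~\ref{change}(a) bounds it by $\kappa_r(w)+\ell(\rho_q(w'))/q$. Part (b) follows in the same way, by treating changed and unchanged levels separately. Part (c) is immediate from the definitions. Part (d) follows from (b) and Lemma~\ref{amalg}.
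\end{proof}

For $r\ge1$, put
\[
U_r:=\{w\in\Gamma\mid\kappa_r(w)\le1/r\text{ and }\mu_r(w)\le1/r\}.
\]
These sets are symmetric and decreasing, and $U_{2r+3}^2\subseteq U_r$. So the finite intersections of their conjugates form a neighborhood basis at $1$ for a group topology on $\Gamma$, which we fix.

\begin{lemma}\label{small}
Let $w_n=b_{n,1}\cdots b_{n,L}$ be products of a fixed number of letters, all with endpoints in one bounded set. Suppose that for each $l$, either the label of $b_{n,l}$ is independent of $n$, or $b_{n,l}$ is eventually invisible at each level. If for each $q$ we have $\rho_q(w_n)=1$ eventually, then $w_n\to1$.
\end{lemma}
\begin{proof}
The hypotheses are preserved under conjugation by a fixed word, so it suffices to show that $\kappa_r(w_n),\mu_r(w_n)\to0$. Uniformly in $v$ and the base point, $\min C^0(v,vw_n)\to\infty$. By Lemma~\ref{change}(b), \eqref{bdd} and induction, the same holds for every $C^k$. The numerators in \eqref{kappa} are at most $L+1$, so $\kappa_r(w_n)\to0$.

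Let $(S_n,S_n')$ be $r$-pairs for $(v_n,v_nw_n)$. It suffices to show that $\dist(S_n,S'_n)\to0$ along a subsequence. If $S_n$ misses $C^r(v_n,v_nw_n)$, then the two tracks coincide and read the same edges. So assume that $S_n$ meets this set for all $n$. Then $S_\infty$ is infinite, by Lemmas~\ref{change}(b) and~\ref{limtrack}. Fix an eventually regular step $p\to P$, with $P\ge2$ so large that $p$ is $r$-large, and that each constant label $g$ has $|g|\ge2^{-p}$ and forms a singleton class in $\cD_{2^{p-1}}$.

For large $n$, the tracks agree on $[1,p]$ and $\rho_p(w_n)=1$. By Lemma~\ref{track}(b), their endpoints are within $2^{-P}$ of each other, and
\[
\val(S_n)^{-1}\val(S'_n)=m_n^{-1}\,\val_p(S_n)^{-1}\val_p(S'_n)\,m_n
\]
with $m_n$ in a fixed finite set. Apply Lemma~\ref{compare} with $p=p'=q$. It writes the middle factor as $h_1\cdots h_k$, with $k\le3L$ and $\rho_p(b_1\cdots b_k)=1$. If $b_l$ has constant label, then it is visible at level $p$ and $h_l$ is its label. The other $b_l$ are eventually invisible at level $p$, so the constant labels multiply to $1$. For those other letters, $q_l\to\infty$ and the labels tend to $1$, so $h_l\to1$. Hence $h_1\cdots h_k\to1$. Therefore $\limsup_n\dist(S_n,S'_n)\le2^{-P}$, and $P$ was arbitrarily large.
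\end{proof}

\begin{proposition}\label{polish}
The group $\Gamma$ is separable and first-countable. For each $g\in\Lambda$, the map $x\mapsto(x,g)\in\Gamma$ is Borel.
\end{proposition}
\begin{proof}
Give $X$ the second-countable topology generated by the Borel sets $t$ and $tg^{-1}$, for all cells $t$. If $x_n\to x$ in this topology, then $(x,g)^{-1}(x_n,g)\to1$ by Lemma~\ref{small}. This gives Borelness, and also a countable dense subgroup $\Gamma'\le\Gamma$. Given $\gamma\in\Gamma$ and $r$, choose $s$ with $U_s^3\subseteq U_r$, and $\gamma'\in\Gamma'\cap\gamma U_s$. Then $\gamma'U_s\gamma'^{-1}\subseteq\gamma U_r\gamma^{-1}$. So conjugates by elements of $\Gamma'$ suffice to generate the topology.
\end{proof}

Let $H$ be the two-sided completion of the Hausdorff quotient of $\Gamma$. It is a Polish group.

\subsection{Completeness}

\begin{theorem}\label{cli}
The group $H$ is CLI.
\end{theorem}
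\begin{proof}
Let $(\delta_n)$ be left-Cauchy in $\Gamma$, and let $w_n:=\delta_{m_n}\delta_{m'_n}^{-1}$, where $m_n,m_n'\to\infty$. We must show that $w_n\to1$. Conjugating $w_n$ by a fixed word replaces $(\delta_n)$ by a left translate, which is again left-Cauchy. So it suffices to show that $\kappa_r(w_n),\mu_r(w_n)\to0$ for each $r$. Put
\[
w_n^i:=\delta_i^{-1}w_n\delta_i=(\delta_i^{-1}\delta_{m_n})(\delta_i^{-1}\delta_{m_n'})^{-1}.
\]
For each neighborhood $U$ of $1$,
\begin{equation}\label{tail}
\text{for all large $i$, we have $w_n^i\in U$ for all large $n$.}
\end{equation}
Write $\delta_n=\delta_i(\delta_i^{-1}\delta_n)$ and use Lemma~\ref{norms}. We see that each sequence $(\rho_q(\delta_n))_n$ is eventually constant, that all $\kappa_0(\delta_n)$ are bounded by an integer $K$, and that
\[
\eta(q):=\sup_n\ell(\rho_q(\delta_n))/q\to0\qquad\text{as }q\to\infty.
\]

\medskip\noindent\emph{Step 1: $\kappa_r(w_n)\to0$.}
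The first ratio in \eqref{kappa} eventually vanishes for each $q$, and is at most $2\eta(q)$. For the second, we use induction on $r$. Uniformly in $v$ and the base point, $\min C^r(v,vw_n)\to\infty$. For $r=0$ this holds because each $\rho_p(w_n)$ is eventually trivial. For $r>0$ it follows from the induction hypothesis and Lemma~\ref{norms}(c).

Given $\eps>0$, fix $i$ with $\kappa_r(w_n^i)\le\eps$ for large $n$. Consider the words
\[
u_0:=v,\qquad u_1:=v\delta_i,\qquad u_2:=vw_n\delta_i=u_1w_n^i,\qquad u_3:=vw_n.
\]
By symmetry, we treat only the ratio for $u_0$. Let $p\in C^r(u_0,u_3)$ and $\sigma_{u_0}(p)\le q\le p$. By Lemma~\ref{triangle}, there is a least $s$ with $p\in C^r(u_s,u_{s+1})$. Then $t_p(u_0)=t_p(u_s)$ and $f_p(u_0)=f_p(u_s)\rho_p(u_s^{-1}u_0)$. For large $n$, uniformly in all choices,
\[
\bigl(\ell(\rho_q(f_p(u_s)))+1\bigr)/q\le\eps.
\]
If $s=1$, this is the choice of $i$. If $s=0$ or $s=2$, it follows from Lemma~\ref{change}(b) for the fixed word $\delta_i$ and from \eqref{bdd}, since $p\to\infty$. In particular $q\ge1/\eps$. As $u_s^{-1}u_0$ is a product of at most three words $\delta_j^{\pm1}$, the ratio for $u_0$ is at most $\eps+3\sup_{q\ge1/\eps}\eta(q)$. This completes Step~1.

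\medskip
Now let $(S_n,S'_n)$ be $r$-pairs for $(v_n,v'_n)$, where $v'_n=v_nw_n$. It remains to show that $\dist(S_n,S'_n)\to0$ along a subsequence. By Step~1 and Lemma~\ref{norms}(c), $\min C^{r+1}(v_n,v_n')\to\infty$. So for each $p$, eventually $\rho_p(v_n)=\rho_p(v'_n)$ and the two tracks agree on $[1,p]$.

\medskip\noindent\emph{Step 2: the case where $S_\infty$ is finite.}
Let $q:=\max S_\infty$. If $q$ is the top of $S_n$ for infinitely many $n$, then the values eventually agree for those $n$. Otherwise $S_n$ has a step $p_n\to q$ with $p_n\to\infty$. For large $n$ we have $q\notin C^{r+1}(v_n,v'_n)$, hence $p_n\notin C^r(v_n,v'_n)$. So $S'_n$ has the same step.

Fix $j$ such that $\rho_q(\delta_i)$ is constant for $i\ge j$. Fix $i\ge j$ and put $\gamma:=\delta_i\delta_j^{-1}$. No level $\le q$ is changed for $(v_n,v_n\gamma)$ or for $(v'_n,v'_n\gamma)$. For large $n$, neither is any level $\ge p_n$. Indeed, otherwise Lemma~\ref{change}(b) and \eqref{bdd} would contradict $\sigma_{v_n}(p_n)=\sigma_{v'_n}(p_n)\le q$.

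Hence $S_n,S'_n$ are also $r$-tracks for $v_n\gamma,v'_n\gamma$, with the same values as before. The part of $C^r$ at levels $\ge p_n$ is the same for $(v_n\gamma,v'_n\gamma)$ as for $(v_n,v'_n)$, and below $p_n$ the tracks agree. By Lemma~\ref{norms}(b), they form an $(r+2K)$-pair for $(v_n\gamma,v'_n\gamma)$. Thus, for large $n$,
\[
\dist(S_n,S_n')\le\mu_{r+2K}(\gamma^{-1}w_n\gamma)=\mu_{r+2K}(\delta_jw_n^i\delta_j^{-1}).
\]
Since $j$ is fixed, \eqref{tail} makes the right side arbitrarily small for large $i$ and $n$.

\medskip\noindent\emph{Step 3: the case where $S_\infty$ is infinite.}
Put $r_0:=r+K$ and $r_{j+1}:=4r_j+9$. Let $\gamma_0:=1$. Choose a subsequence $\gamma_1,\gamma_2,\dots$ of $(\delta_n)$ so sparse that for each $j\ge1$,
\begin{equation}\label{sparse}
\mu_{r_{j+1}}(\gamma_j^{-1}\gamma_{j+1})\le2^{-j},\qquad
\mu_{r_j}(\gamma_j^{-1}w_n\gamma_j)\le2^{-j}\quad\text{for large }n.
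\end{equation}
Starting from $S_n^0:=S_n$ and $T_n^0:=S'_n$, we construct a ladder of tracks $S_n^j$ for $v_n\gamma_j$ and $T_n^j$ for $v'_n\gamma_j$. Each rung $(S^j_n,T^j_n)$ will be an $r_j$-pair, and the sides $(S_n^j,S_n^{j+1})$ and $(T_n^j,T_n^{j+1})$ will be $r_{j+1}$-pairs. To extend the ladder, apply Lemma~\ref{amalg} twice: first to put $S_n^{j+1}$ between $S_n^j$ and $T_n^j$, then to put $T_n^{j+1}$ between $S_n^{j+1}$ and $T_n^j$.

Step~1 also applies to the sequence $(\gamma_j^{-1}\delta_n)_n$. So for fixed $j$ and $p$,
\begin{equation}\label{rung}
\rho_p(v_n\gamma_j)=\rho_p(v'_n\gamma_j)\quad\text{and}\quad S_n^j\cap[1,p]=T^j_n\cap[1,p]\qquad\text{for large }n.
\end{equation}

\emph{Claim.} After passing to a subsequence, every $S^j_\infty$ is infinite, and there are $g_j\in\Lambda$ such that for each $j$ and all large $n$,
\[
\val(S_n^j)^{-1}\val(S_n^{j+1})=g_j=\val(T_n^j)^{-1}\val(T_n^{j+1}).
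\]

We argue by induction on $j$ and then diagonalize. Suppose $S^j_\infty$ is infinite, and put $\gamma:=\gamma_j^{-1}\gamma_{j+1}$. Take an $r_{j+1}$-large $q$ such that the letters of $\gamma$ are visible at level $q$, their images there form a reduced word, and their labels form singleton classes in $\cD_{2^{q-1}}$. For any $u$, the changed levels $\ge q$ for $(u,u\gamma)$ form an initial segment of $[q,\infty)$. Indeed, an edge of the geodesic at level $p$ which lies in $L_p$ projects to such an edge at every level in $[q,p]$. After passing to a subsequence, we are in one of two situations.

\emph{(i) Some fixed level $\ge q$ is unchanged for $(v_n\gamma_j,v_n\gamma_{j+1})$, for all $n$.} By \eqref{rung}, it is eventually unchanged for the primed words too, and so are all higher levels. On each side of the ladder, the two tracks then have the same steps from these levels and read the same edges at them. So $S_\infty^{j+1}$ is infinite. Let $p=p'$ start a sufficiently high, eventually regular step. Then
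\[
\val_p(S_n^j)^{-1}\val_{p'}(S_n^{j+1})=1=\val_p(T_n^j)^{-1}\val_{p'}(T_n^{j+1}).
\]

\emph{(ii) Every level $\ge q$ is eventually changed.} The same then holds for the primed words. The level $p^*$ of Lemma~\ref{compare} for $(S_n^j,S_n^{j+1})$ tends to infinity and belongs to $S_n^{j+1}$. So $S_\infty^{j+1}$ is infinite, by Lemmas~\ref{change}(b) and~\ref{limtrack}. Let $p\in S^j_\infty$ and $p'\in S_\infty^{j+1}$ start eventually regular steps to levels above $q$. By Lemma~\ref{compare} and the choice of $q$,
\[
\val_p(S_n^j)^{-1}\val_{p'}(S_n^{j+1})=\lambda\bigl(\rho_q(e_p(v_n\gamma_j))^{-1}\rho_q(e_{p'}(v_n\gamma_{j+1}))\bigr).
\]
This is a product of at most $3\ell(\gamma)$ labels of letters of $\gamma^{\pm1}$. By \eqref{rung}, the corresponding formula for $T$ eventually gives the same element.

In both situations, Lemma~\ref{track}(b) and \eqref{rung} now show that the two sides of the Claim's equation eventually agree and range over a finite set. A further subsequence makes them constant. This proves the Claim.

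By Lemmas~\ref{track}(b) and~\ref{limtrack}, together with \eqref{rung}, we may also assume that for each $j$ and arbitrarily large $P$, the endpoints of $S^j_n$ and $T_n^j$ eventually lie in one fixed cell of level $P$. So they converge to a common point $z_j\in X$. Put $h_j:=g_0\cdots g_{j-1}$. By continuity of the action, $z_j=z_0h_j$. By \eqref{sparse},
\[
|g_j|+d(z_j,z_{j+1})\le2^{-j}\qquad(j\ge1).
\]
Thus $(h_j)$ is left-Cauchy and $(z_0h_j)$ converges. \emph{Since $X$ is left-complete, $(h_j)$ converges in $G$.} Consequently
\[
\eps_j:=\sup\{|h_jgh_j^{-1}|\mid |g|\le2^{-j}\}\to0.
\]
For each $j\ge1$ and large $n$, the Claim gives
\[
\val(S_n)^{-1}\val(S'_n)=h_j\,\val(S_n^j)^{-1}\val(T_n^j)\,h_j^{-1},
\]
which has norm at most $\eps_j$ by \eqref{sparse}. The endpoints of $S_n$ and $S_n'$ both tend to $z_0$. Hence $\dist(S_n,S_n')\to0$.
\end{proof}

\section{The reduction}\label{sec:red}

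In this section, we reduce $E^X_G$ to an action of $H$. We first check that $H$ remembers the size of paths.

\begin{lemma}\label{lower}
If $w\in U_r$ is a path and $r\ge5$, then $|\lambda(w)|\le1/r$.
\end{lemma}
\begin{proof}
Take the starting point of $w$ as base point. Let $S$ be the track for the word $1$ with top $N$ and all steps regular. Then $\val(S)=1$, and $(S,S)$ is a $1$-pair. Since $c(w)\le\kappa_0(w)\le1$, Lemma~\ref{amalg} gives a $5$-pair $(S,S')$ for $(1,w)$. All $f_q(w)$ are trivial, so $S'$ reads $\rho_N(w)$ at level $N$ and nothing afterward. For large $N$, Lemma~\ref{track}(a) gives $\val(S')=\lambda(w)$. Hence $|\lambda(w)|\le\mu_r(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{half2}]
Let $X_0$ be the set of $x$ such that for each $g\in\Lambda$ and each cell $t\ni xg$, we have $xgh\in t$ for comeagerly many $h$ in some neighborhood of $1$. This set is Borel and $\Lambda$-invariant. By the Baire property, $\{h\mid xh\in X_0\}$ is comeager for every $x$. By large section uniformization \cite[18.6]{Kec}, some Borel map sends each point to a point of $X_0$ in the same orbit. So it suffices to classify the restriction of $E^X_G$ to $X_0$.

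For points of $X_0$, write $x_n\leadsto y$ if $x_n=yk_n$ with $k_n\to1$. In this case $x_ng\leadsto yg$ for $g\in\Lambda$. Also $x_n$ eventually lies in each cell containing $y$, since that cell and the cell of $x_n$ of the same level are both comeager near $x_n$ in the orbit.

A product of consecutive letters is determined by its starting point and its \defn{pattern}, the sequence of signs and labels of its letters. Write $\pi(x)$ for the path from $x$ with pattern $\pi$. Lemma~\ref{small} shows that if $x_n\leadsto y$, then
\begin{equation}\label{conv}
\pi(x_n)\to\pi(y)\ \text{ for each pattern }\pi,\qquad (x_n,g_n)\to1\ \text{ whenever }\Lambda\ni g_n\to1.
\end{equation}

We use the same notation for a word and its image in $H$. For $x\in X_0$, put
\[
Z(x):=\overline{\{(w,x\lambda(w))\mid w\text{ a path from }x\}}\subseteq H\times X.
\]
There are countably many patterns, so by Proposition~\ref{polish}, $Z$ is a Borel map into the Effros Borel space of $H\times X$. Left translation in the first coordinate gives a Borel action of $H$ on that space. By Theorem~\ref{cli}, it suffices to show that $Z$ is a reduction to this action.

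Suppose $hZ(y)=Z(x)$. Then $(h,y)\in Z(x)$, so there are paths $w_n$ from $x$ with $w_n\to h$ and $x\lambda(w_n)\to y$. The words $w_n^{-1}w_m$ are paths tending to $1$. By Lemma~\ref{lower}, $(\lambda(w_n))$ is left-Cauchy. By left-completeness it converges, so $y\in xG$.

For the converse, say that $h\in H$ \defn{leads from $x$ to $y$} if $h=\lim w_n$ for paths $w_n$ from $x$ whose endpoints satisfy $x_n\leadsto y$. In that case $w_n\pi(x_n)\to h\pi(y)$ for each $\pi$, by \eqref{conv}, and the endpoints of these paths converge to that of $\pi(y)$. So $hZ(y)\subseteq Z(x)$.

Moreover, $h^{-1}$ then leads from $y$ to $x$. To see this, write $x_n=yk_n$ with $k_n\to1$, and $w_n^{-1}=\pi_n(x_n)$. By \eqref{conv}, we can choose $k'_n\in\Lambda$ so close to $k_n$ that $k_n'\to1$, that $\pi_n(yk'_n)\to h^{-1}$, and that the endpoints of $\pi_n(yk'_n)$ tend to $x$ in the sense of $\leadsto$. The paths $(y,k_n')\,\pi_n(yk'_n)$ are then as required. Hence $hZ(y)=Z(x)$.

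Finally, let $x,y\in X_0$ with $y=xg$. Take $\Lambda\ni g_n\to g$, so that $x_n:=xg_n\leadsto y$. By \eqref{conv}, $(x_n,g_n^{-1}g_m)\to1$ as $m,n\to\infty$. After thinning out $(g_n)$, the paths
\[
(x,g_0)\,(x_0,g_0^{-1}g_1)\cdots(x_{n-1},g_{n-1}^{-1}g_n)
\]
form a left-Cauchy sequence. Its limit in the CLI group $H$ leads from $x$ to $y$. So $Z(x)$ and $Z(y)$ lie in the same $H$-orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
CLI-classifiable relations are pinned by Hjorth's theorem. Conversely, let $E$ be pinned. By (A3) and (A1), $E$ is Borel reducible to the orbit equivalence relation of a free Polish $G$-space, for some Polish group $G$. By Theorem~\ref{half1}, we may take this space to be left-complete. Now apply Theorem~\ref{half2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ext}]
We may assume that $F$ is induced by a CLI group, so that its classes are Borel. Let $\tau$ be a virtual $E$-class. By absoluteness, $f(\tau)$ is a virtual $F$-class. By Hjorth's theorem, it is forced to be equivalent to a ground model point $z$. Then $\tau$ is a virtual class of the restriction of $E$ to $f^{-1}([z]_F)$, which is also pinned. So $E$ is pinned, and Theorem~\ref{main} applies.
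\end{proof}

\end{document}
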